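# Function fields over unspecified ground fields are determined by their mod-ℓ Milnor ring in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell$ be a prime. The mod-$\ell$ Milnor ring of a field records which symbols $\{x,y\}$ vanish; for $\ell=2$ this is essentially the information contained in the Witt ring. Function fields of dimension at least two over algebraically closed fields are known to be determined by this ring.

We treat the absolute form of the problem, in which the ground fields are not algebraically closed and no relation between them is assumed. We attach to a field $k'$ an invariant $\rho(k')$, which vanishes for local fields and for all Laurent series fields and is bounded by the virtual cohomological dimension. Let $K'$ be a function field of dimension at least $3$ over $k'$, and $K$ one of dimension at least $\rho(k')+7$ over an arbitrary field. We prove that every isomorphism of their mod-$\ell$ Milnor rings respecting $-1$ comes, up to a scalar and signs, from an isomorphism of perfect closures. In particular, such fields are Witt equivalent if and only if their perfect closures are isomorphic.

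## Introduction

Fix a prime $\ell$. An *equivalence* between fields $K$ and $K'$ is an isomorphism $\Phi\colon K^\times/K^{\times\ell}\to K'^\times/K'^{\times\ell}$ with $\Phi(-1)=-1$ such that
$$\{x,y\}=0\ \text{ in } K_2(K)/\ell\quad\Longleftrightarrow\quad\{\Phi x,\Phi y\}=0\ \text{ in } K_2(K')/\ell .$$
For $\ell=2$, Harrison's criterion says that an equivalence exists exactly when $K$ and $K'$ are *Witt equivalent*, i.e., have isomorphic Witt rings (see [PSCL]). For local and global fields this relation is much coarser than isomorphism. We ask whether it forces an isomorphism for function fields of higher dimension.

The question has two origins. In the theory of quadratic forms, P. Gładki and M. Marshall studied Witt equivalence of function fields over global fields, and of function fields of curves over local fields [GM1, GM2]. They obtained necessary conditions, such as Witt equivalence of the ground fields under additional hypotheses.

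In anabelian geometry, the question is the mod-$\ell$ version of F. Bogomolov's program [Bo]. Fields were reconstructed from Milnor K-theory with integral or rational coefficients by Bogomolov–Tschinkel [BT2], Cadoret–Pirutka [CP] and A. Topaz [To3]. Modulo $\ell$, Topaz [To1] treated dimension at least $5$ over algebraically closed fields, given the rational quotients as extra data. A recent preprint [OA] removes the extra data and reaches dimension $2$, again over algebraically closed fields.

Over other ground fields a new difficulty appears. The constants have nontrivial classes modulo $\ell$-th powers, and an equivalence need not respect them. Even a field automorphism may move the ground field: exchange $s$ and $x_1$ in $\mathbb Q_p(s)(x_1,\dots,x_n)$. We therefore impose no compatibility with the ground fields.

By a *function field* $K/k$ we mean a finitely generated transcendental extension of characteristic $\ne\ell$. We write $K^i$ for the perfect closure. The *rank* of a valuation $u$ of $k$ is $\operatorname{rk}u=\dim_{\mathbb F_\ell}uk/\ell\,uk$, and the *generic rank* of $k$ is
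$$\rho(k)=\min_R\ \sup\{\operatorname{rk}u\mid R\subseteq\mathcal O_u\},$$
where $R$ runs through the finitely generated subrings of $k$.

**Theorem 1.** *Let $K/k$ and $K'/k'$ be function fields with*
$$\operatorname{trdeg}(K'/k')\ge3,\qquad \operatorname{trdeg}(K/k)\ge\rho(k')+7 .$$
*For every equivalence $\Phi$ between $K$ and $K'$ there are an isomorphism $\iota\colon K^i\to K'^i$ and $a\in\mathbb F_\ell^\times$ such that $\Phi(x)\equiv\pm\iota(x)^a$ modulo $\ell$-th powers for all $x\in K^\times$.*

Nothing is assumed about $k$. The generic rank is easy to bound (Example 4.1), and we obtain the following classification.

**Theorem 2.** *Let $\ell=2$ and let $K'/k'$ be a function field of transcendence degree at least $3$. Define $n$ in either of the following ways:*

1. *$n=7$, if $k'$ has finitely many square classes or is henselian for a nontrivial real-valued valuation (for instance a local field, or $k_0(\!(t)\!)$ with $k_0$ arbitrary);*
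2. *$n=\operatorname{cd}_2k'(\sqrt{-1})+7$, if this number is finite.*

*Let $K$ be a function field of transcendence degree at least $n$ over any field. Then $K$ and $K'$ are Witt equivalent if and only if $K^i\cong K'^i$.*

For example, $\mathbb Q_3$ and $\mathbb Q_7$ are Witt equivalent, but $\mathbb Q_3(x_1,\dots,x_7)$ and $\mathbb Q_7(x_1,\dots,x_7)$ are not. In Galois-theoretic terms we get an absolute birational anabelian theorem.

**Theorem 3.** *Let $K/k$ and $K'/k'$ be as in Theorem 1, and suppose that both contain $\sqrt{-1}$ and a primitive $\ell$-th root of unity. If their maximal pro-$\ell$ Galois groups have isomorphic $\mathbb F_\ell$-cohomology rings, then $K^i\cong K'^i$.*

**Remark.** We do not expect the constant $7$ to be optimal. Our results do not cover smaller dimensions, nor the case where both ground fields have infinite generic rank. The proofs do not use [OA].

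### Structure of the paper

- Section 1 recalls how valuations are detected by commuting characters and collects some tools.
- Section 2 proves the reconstruction theorem when both ground fields are algebraic over finite fields. As in [To1], the last step uses the theorem of Evans–Hrushovski and Gismatullin.
- Section 3 assembles isomorphisms of residue fields into an isomorphism of the fields themselves, without using a common ground field.
- Section 4 contains the key point. Constant reductions of $K'$ of maximal rank correspond to valuations of $K$ without transcendence defect.
- Section 5 applies Sections 3 and 4 twice, once on each side, and proves the theorems.

## 1. Commuting characters and valuations

Purely inseparable extensions in characteristic $\neq\ell$ change neither the mod-$\ell$ Milnor ring nor the set of valuations. Finite extensions do not increase $\rho$. So we may assume, when convenient, that a ground field is perfect and algebraically closed in the function field.

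A valuation of $K/k$ is *divisorial* if it is trivial on $k$ and its residue field has transcendence degree one less than $K$. A field is *locally finite* if it is algebraic over a finite field. For general valuation theory we refer to [EP].

### 1.1. Inertia and decomposition

For any field $K$ put
$$V(K)=K^\times/\pm K^{\times\ell},\qquad \mathcal G(K)=\operatorname{Hom}(V(K),\mathbb F_\ell),$$
the latter with the topology of pointwise convergence. Characters $\sigma,\tau\in\mathcal G(K)$ *commute* if $\sigma(x)\tau(1-x)=\sigma(1-x)\tau(x)$ for all $x\ne0,1$. Equivalently, $\sigma\wedge\tau$ factors through $K_2(K)/\ell$. The words centralizer and centre refer to this relation.

**Definition 1.1.** A *weak equivalence* is an isomorphism $\Phi\colon V(K)\to V(K')$ whose transpose preserves commutation in both directions. It is *geometric* if it is a scalar multiple of the map induced by an isomorphism $K^i\to K'^i$.

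Every equivalence induces a weak equivalence.

For a valuation $v$, let $I_v\subseteq D_v\subseteq\mathcal G(K)$ be the annihilators of $\mathcal O_v^\times$ and of $1+\mathfrak m_v$. Then $I_v=\operatorname{Hom}(vK,\mathbb F_\ell)$ and $D_v/I_v=\mathcal G(Kv)$. Two elements of $D_v$ commute if and only if their images in $\mathcal G(Kv)$ do. If $v,w$ are incomparable, with finest common coarsening $z$, the approximation theorem gives
$$D_v\cap D_w=I_z.\tag{1}$$

We call $\sigma$ *inertial* if it lies in some $I_v$. By (1), there is then a coarsest such valuation, denoted $v_\sigma$. The inertial characters form a closed set, because the space of valuations is compact in the patch topology.

The next theorem comes from the theory of rigid elements and commuting pairs [AEJ, BT1]. In this form it is the main theorem on C-pairs of [To2], for $n=1$.

**Theorem 1.2.** *If $\sigma,\tau\in\mathcal G(K)$ commute, there is a valuation $v$ with $\sigma,\tau\in D_v$ such that $\langle\sigma,\tau\rangle$ has cyclic image in $D_v/I_v$.*

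The following consequences are of a standard kind (cf. [To2]).

**Lemma 1.3.**

1. *The centralizer of an inertial character $\sigma$ is $D_{v_\sigma}$.*
2. *If the centralizer of $\sigma$ is not commutative, then $\sigma$ is inertial.*
3. *If $A$ is a set of commuting inertial characters, there is a coarsest valuation $v$ with $A\subseteq I_v$, and the centralizer of $A$ is $D_v$.*

*Proof.* (1) Clearly $D_{v_\sigma}$ centralizes $\sigma$. Let $\tau$ commute with $\sigma$, and take $v$ as in Theorem 1.2. By (1), $v$ is comparable with $v_\sigma$. If $v$ refines $v_\sigma$, then $\tau\in D_v\subseteq D_{v_\sigma}$. Otherwise $\sigma\notin I_v$, so $\tau\in\langle\sigma\rangle+I_v\subseteq I_{v_\sigma}$.

(2) Suppose that $\sigma$ is not inertial and commutes with $\tau_1,\tau_2$. Theorem 1.2 gives valuations $v_j$ with $\sigma\in D_{v_j}$ and $\tau_j\in\langle\sigma\rangle+I_{v_j}$. They are comparable by (1). For the finer one $v$, both $\tau_j$ lie in the commutative group $\langle\sigma\rangle+I_v$.

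(3) By the first part and (1), the valuations $v_\sigma$ with $\sigma\in A$ form a chain. Take the intersection of their rings. ∎

### 1.2. Visible valuations

Adapting the terminology of Topaz, we call $v$ *visible* if it is the coarsest valuation with inertia group $I_v$ and if $\mathcal G(Kv)$ is nonzero with trivial centre.

The first condition holds if $vK$ has a smallest nonzero convex subgroup which is not $\ell$-divisible. The second holds if $Kv$ has two distinct discrete valuations, by (1) and Lemma 1.3(1). In particular, divisorial valuations are visible in transcendence degree at least $2$.

**Lemma 1.4.** *A weak equivalence induces a bijection $v\leftrightarrow v'$ between visible valuations, matching $I_v$ with $I_{v'}$ and $D_v$ with $D_{v'}$. It therefore induces a residual weak equivalence $V(Kv)\to V(K'v')$.*

*Proof.* The group $I_v$ is the centre of $D_v$, and $D_v$ is the centralizer of $I_v$. By Lemma 1.3(2), the group $A\subseteq\mathcal G(K')$ matching $I_v$ consists of inertial characters. Let $v'$ be given by Lemma 1.3(3). Then $D_{v'}$ matches $D_v$. Moreover $I_{v'}$ contains $A$ and is central in $D_{v'}$, so $I_{v'}=A$. ∎

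We also need to transport some inertia which is not visible. Density statements of this type go back to F. Pop [Po].

**Lemma 1.5.** *Let $K/k$ be a function field of transcendence degree at least $2$, and let $w$ refine a divisorial valuation $z$. Every weak equivalence carries $I_w$ to inertial characters. Consequently, the residual weak equivalence at $z$ carries inertial characters of $Kz$ to inertial characters.*

*Proof.* By Lemma 1.3(2) and closedness, it suffices to approximate each $\sigma\in I_w$ by characters with noncommutative centralizer. As $z$ is visible, we may assume $\sigma\notin I_z$.

View $K$ as a function field in one variable over a subfield on which $z$ is trivial, and extend constants to $L_0=(Kz)^i$. We get a function field $M/L_0$ with a rational place above $z$, of ramification index prime to $\ell$. Let $\pi$ be a uniformizer at this place, and write $\operatorname{ord}f$ and $\operatorname{lc}f\in L_0^\times$ for the order and leading coefficient of $f$. Let $\bar w$ be the valuation of $L_0$ induced by $w$, with value group $\Gamma$. Then
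$$\sigma(f)=a\operatorname{ord}f+\eta(\bar w(\operatorname{lc}f)),\qquad a\in\mathbb F_\ell,\quad 0\ne\eta\in\operatorname{Hom}(\Gamma,\mathbb F_\ell).$$

We may choose $\pi$ so that $M=L_0(\pi,y)$, the place being the origin of an irreducible plane curve $y=g(\pi,y)$ with $g\in(\pi,y^2)$. After rescaling $\pi$ and $y$, the coefficients of $g$ are $\bar w$-integral.

For $\gamma\in\Gamma_{>0}$, give $L_0(\pi)$ the Gauss valuation with $\pi\mapsto\gamma$. By Hensel's lemma, the equation has a root $y$ of value $\ge\gamma$ in the henselization. This defines a valuation $w_\gamma$ of $M$ with value group $\Gamma$, whose residue field is a rational function field $(L_0\bar w)(s)$. That field is algebraic over $Kw_\gamma$, so $Kw_\gamma$ has two distinct discrete valuations. Hence $\eta\circ w_\gamma\in\mathcal G(K)$ has noncommutative centralizer.

Every $f\in M^\times$ has the form $\pi^nP(\pi,y)/Q(\pi,y)$ with $P(0,0)Q(0,0)\ne0$. Thus $w_\gamma(f)=\gamma\operatorname{ord}f+\bar w(\operatorname{lc}f)$ for large $\gamma$. Letting $\gamma\to\infty$ with $\eta(\gamma)=a$, we get $\eta\circ w_\gamma\to\sigma$.

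For the last assertion, note that an inertial $\sigma'\in D_{z'}$ has $v_{\sigma'}$ comparable with $z'$. Its residual character is therefore inertial. ∎

### 1.3. Detecting classes along divisors

**Lemma 1.6.** *Let $K/k$ be a function field of transcendence degree at least $2$, and let $f,g\in V(K)$ with $g\notin\langle f\rangle$. There is a divisorial valuation $z$ such that $D_z$ kills $f$ but not $g$.*

*Proof.* Choose representatives in $K^\times$, taking $f=1$ if its class is trivial, and put $L=K(f^{1/\ell})$. The polynomials $T^\ell\pm g$ are irreducible over $L$.

Let $x_1,\dots,x_{d-1},y$ be a separating transcendence basis of $K/k$. The field $K_0=k(x_1,\dots,x_{d-1})$ is Hilbertian. Choose a primitive element $\theta$ of $L/K_0(y)$. Replacing $\theta$ by $\theta+y$ if necessary, we may assume that $L/K_0(\theta)$ is finite separable.

By Hilbert's irreducibility theorem, there is a place of $L$ above $\theta=c$, for some $c\in K_0$, with residue field $K_0(\bar y)$, at which $f,g$ are units and $T^\ell\pm\bar g$ remain irreducible. Its restriction $z$ to $K$ has the same residue field, in which $\bar f$ is an $\ell$-th power. ∎

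**Corollary 1.7.** *Let $\Phi\colon V(K)\to V(K')$ be a weak equivalence, where $K'/k'$ is a function field of transcendence degree at least $2$, and let $\iota\colon K\to K'^i$ be an embedding. Suppose that every divisorial valuation $z'$ of $K'/k'$ corresponds under $\Phi$ to $z'\circ\iota$. Then $\iota_*\colon V(K)\to V(K')$ is a scalar multiple of $\Phi$.*

*Proof.* If $D_{z'}$ kills $\Phi g$, then $g$ is represented in $1+\mathfrak m_{z'\circ\iota}$, so $D_{z'}$ kills $\iota_*g$. By Lemma 1.6, $\iota_*g\in\langle\Phi g\rangle$ for all $g$. A linear map for which every nonzero vector is an eigenvector is scalar. ∎

## 2. Locally finite ground fields

In this section all ground fields are locally finite. Such a field $F$ has only the trivial valuation, and $\dim V(F)\le1$. A visible valuation thus has transcendental residue field.

It follows that the largest rank of a visible valuation of $K/k$ is $\operatorname{trdeg}(K/k)-1$. So weakly equivalent function fields have the same transcendence degree. In transcendence degree $2$, the nontrivial visible valuations are exactly the divisorial ones.

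### 2.1. Curves

**Lemma 2.1.** *Let $N,N'$ be function fields in one variable, with $N'$ of genus $0$. Suppose that a weak equivalence between them matches the inertial characters. Then for every subfield $e\subseteq N$ with $[N:e]<\infty$, the kernel of $V(e)\to V(N)$ has dimension at most $3$.*

*Proof.* Let $F,F'$ be the full constant fields. By Lemma 1.3(1), the places of $N$ and $N'$ are matched together with their decomposition groups.

We have $V(F)\ne0$ exactly when the $\ell$-power roots of unity in $F$ form a finite group not contained in $\{\pm1\}$. This property passes to finite extensions, and it descends along extensions of degree prime to $2(\ell-1)$. By the Weil bounds, $N$ has places of such degree. So $\dim V(F)$ is the minimum of $\dim V(NP)$ over the places $P$, and hence $\dim V(F)=\dim V(F')$.

The everywhere unramified classes in $V(N)$ form an extension of $\operatorname{Pic}(N)[\ell]$ by $V(F)$, and likewise for $N'$. Therefore $\operatorname{Pic}(N)[\ell]=0$.

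The same holds for every intermediate field $e\subseteq b\subseteq N$. Indeed, the Jacobian of $b$ is an isogeny factor of that of $N$ over a finite field of definition, and isogenous abelian varieties over a finite field have equally many points. In particular the torsion group $\operatorname{Pic}^0(e)$ is $\ell$-divisible. So every divisor of $e$ of degree $0$ modulo $\ell$ is principal modulo $\ell$.

Let $g$ be a nonconstant class in the kernel, represented by an $\ell$-th power in $N$, and put $b=e(g^{1/\ell})\subseteq N$. Let $\Sigma$ be the support of $\operatorname{div}g$ modulo $\ell$. A class in $V(e)$ ramified only in $\Sigma$ becomes unramified in $b$, hence constant. By Kummer theory its divisor modulo $\ell$ is a multiple of $\operatorname{div}g$. Thus $|\Sigma|\le2$.

A space of vectors, each with at most two nonzero coordinates, has dimension at most $2$. The constants contribute at most one further dimension. ∎

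### 2.2. Surfaces

**Proposition 2.2.** *Let $\Psi\colon V(\kappa)\to V(\kappa')$ be a weak equivalence of function fields of transcendence degree $2$. Let $e\subseteq\kappa$ be a subfield of transcendence degree $1$, and let $W\subseteq V(\kappa')$ be the image of $V(e)$. Suppose that $f_1,\dots,f_7\in\kappa'^\times$ have linearly independent classes in $W$.*

*Let $S$ be a smooth projective model of $\kappa'$ over the algebraic closure of its constant field, on which $\bigcup_j\operatorname{supp}\operatorname{div}f_j$ has simple normal crossings. If two irreducible curves $C_1,C_2\subset S$ meet, then $\operatorname{ord}_{C_1}$ and $\operatorname{ord}_{C_2}$ modulo $\ell$ are linearly dependent on $W$.*

*Proof.* We may assume that $e$ is algebraically closed in $\kappa$, that $C_1\ne C_2$, and that both characters are nonzero on $W$.

The constant extension is unramified at every valuation. So each divisorial valuation of $S$ gives one of $\kappa'$ with the same inertia, and then, via $\Psi$, a divisorial valuation $z$ of $\kappa$. Call it *vertical* if $z$ is nontrivial on $e$, and call the induced place of $e$ its *centre*. The curves $C_1,C_2$ are vertical, and it suffices to show that they have the same centre. Let $x\in C_1\cap C_2$.

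*Step 1: every exceptional divisor over $x$ is vertical.* At most two branches of the given divisor pass through $x$. So a subspace of $\langle f_1,\dots,f_7\rangle$ of dimension at least $5$ is represented by units at $x$. These classes have constant residues on the exceptional divisor, so a subspace of dimension at least $4$ has trivial residues.

If $z$ were trivial on $e$, the kernel of $V(e)\to V(\kappa z)$ would have dimension at least $4$. The exceptional divisor has genus $0$, so this contradicts Lemmas 1.5 and 2.1.

*Step 2: the centre is constant.* After blowing up, $C_1$ and $C_2$ are joined by a chain of exceptional curves over $x$, consecutive curves crossing transversally. It suffices to treat one crossing. In local coordinates there, each primitive vector of $\mathbb N^2$ defines a monomial divisorial valuation, and all of these are vertical.

Suppose that $(1,0)$ and $(0,1)$ have different centres. Repeatedly replace one of the two vectors by their sum, keeping the centres different. We obtain nested cones with bases $r_n,s_n$ of $\mathbb Z^2$. The union of the dual cones defines a total order on $\mathbb Z^2$, hence a monomial valuation $m$ with value group $\mathbb Z^2$. For each function $f$ and all large $n$, its orders at $r_n$ and $s_n$ are $\langle r_n,m(f)\rangle$ and $\langle s_n,m(f)\rangle$.

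Pass to a subsequence on which $r_n,s_n$ are constant modulo $\ell$. Their characters then converge to nonzero elements of $I_m$. Let $\xi,\eta\in\mathcal G(\kappa)$ be the matching characters; they commute.

Let $z_n,z_n^\circ$ be the valuations of $\kappa$ attached to $r_n,s_n$, and let $(v,v^\circ)$ be a cluster point of $(z_n,z_n^\circ)$ in the patch topology. Then $\xi\in I_v$ and $\eta\in I_{v^\circ}$. The valuations $v_\xi,v_\eta$ are comparable. The coarser one, $v_0$, is a nontrivial common coarsening of $v$ and $v^\circ$.

If $v_0$ were trivial on $e$, it would be divisorial. It would then correspond to a divisorial coarsening of $m$, which is one of our monomial valuations and is vertical. This is a contradiction, so $v_0$ induces a place $P$ of $e$.

Choose $h\in e$ whose only zero is $P$. Then $v(h)>0$ and $v^\circ(h)>0$. Hence $z_n(h)>0$ and $z_n^\circ(h)>0$ for some $n$, and both have centre $P$. This contradicts the choice of $r_n,s_n$. ∎

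### 2.3. Pencils

A *pencil* of $K/k$ is an intermediate field of transcendence degree $1$ which is algebraically closed in $K$. A prime divisor is *vertical* for a pencil if its valuation is nontrivial on the pencil. On a fixed model, two distinct pencils have only finitely many common vertical prime divisors.

We use two further facts.

**(F)** Let $Y$ be a normal variety over a field $E$ of characteristic $\ne\ell$, with $E$ algebraically closed in $E(Y)$. Then $V(E)$ has finite index in the group of classes unramified along all prime divisors of $Y$. This follows from Kummer theory and the finiteness of the geometric $H^1(\,\cdot\,,\mu_\ell)$ of the regular locus.

**(D)** Infinitely many pairwise disjoint irreducible curves on a smooth projective surface over an algebraically closed field lie in fibres of a morphism onto a smooth curve, with connected fibres [BPS].

**Proposition 2.3.** *Let $\Phi\colon V(K)\to V(K')$ be a weak equivalence of function fields of transcendence degree $d\ge3$. There is a bijection $E\mapsto E'$ between their pencils such that $\Phi V(E)$ and $V(E')$ are commensurable.*

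*Proof.* Fix $E$ and put $W=\Phi V(E)$. Let $X$ be a normal projective model of $K'/k'$, and let $\bar X$ be its base change to $\bar k'$. By (F), there are prime divisors $D_1,D_2,\dots$ of $\bar X$ whose characters are linearly independent on $W$. Choose $f_1,\dots,f_7$ with classes in $W$ and $\operatorname{ord}_{D_i}f_j\equiv\delta_{ij}$ for $i,j\le7$.

Intersect $\bar X$ with $d-2$ generic hyperplanes, over the algebraic closure $\Omega$ of the field generated by their coefficients. By Bertini's theorems, the resulting surface $S_0$ is integral with finitely many singular points. Every prime divisor $D$ of $\bar X$ cuts out an integral curve on it, along which functions on $\bar X$ have the same order as along $D$.

Let $S\to S_0$ be a resolution, an isomorphism outside finitely many points, on which the $f_j$ have a simple normal crossings divisor. Let $D_S$ denote the strict transform of $D\cap S_0$.

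*Step 1: if $\operatorname{ord}_D$ and $\operatorname{ord}_{D^\circ}$ are independent on $W$, then $D_S\cap D^\circ_S=\emptyset$.* Suppose that the curves meet, and choose $g,g^\circ$ with classes in $W$ witnessing the independence.

Spread out $S$, the nine functions, their divisors and the curves $D_S,D_S^\circ,D_{1,S},\dots,D_{7,S}$ over a finitely generated $\bar k'$-subalgebra of $\Omega$. Specialize at a general $\bar k'$-point. We get a surface $S_1$ over $\bar k'$ with the same orders, the same normal crossings property, and two curves which still meet. It maps birationally onto its image in $\bar X$. Its generic point lies over a smooth point $x\in X$ at which the nine functions are units.

A regular system of parameters at $x$ defines a visible valuation $w'$ of rank $d-2$ with residue field $\kappa'=k'(x)$. Let $w$ correspond to it. The field $\kappa=Kw$ has a nontrivial visible valuation, so it has transcendence degree at least $2$. Equality therefore holds in Abhyankar's inequality, and $\kappa$ is a function field of transcendence degree $2$.

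The image of $V(E)$ in the dual of $D_w$ has dimension at least $7$. This dimension would be at most $2$ if $w$ were nontrivial on $E$. So $E$ embeds in $\kappa$, and Proposition 2.2 gives a contradiction.

*Step 2: boundedness.* By (D), the curves $D_{i,S}$ lie in fibres of a fibration $\varphi\colon S\to B$, and almost all of them are supports of entire fibres. Hence the $D_i$ have bounded degree.

Let $Z$ be a component of some $D_i\cap D_j$, $i\ne j$, which meets the smooth locus of $\bar X$. It has codimension $2$, so $S_0$ has a point above the generic point of $Z$. By Step 1, the map $S\to S_0$ is not an isomorphism at that point. So there are only finitely many such $Z$. The $D_i$ are therefore pairwise disjoint on a dense open set $U\subseteq\bar X$.

*Step 3: a nonconstant rational function $h$ on $\bar X$ is constant on infinitely many $D_i$.* By boundedness, after passing to a subsequence, there is an irreducible variety $T$ parametrizing pairwise distinct prime divisors $D_\tau$, in which the $D_i$ are Zariski dense. Shrink $U$ so that $T_x=\{\tau\mid x\in D_\tau\}$ has pure codimension $1$ for $x\in U$.

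The pairs $(\tau,\tau')$ with $D_\tau\cap D_{\tau'}\cap U\neq\emptyset$ form a constructible set which misses a dense subset of $T\times T$. So they lie in a proper closed set $\Delta$.

For general $\tau$ and $x\in D_\tau\cap U$, the set $T_x$ is a union of components of $\Delta_\tau\ne T$. One component lies in $T_x$ for a dense set of such $x$. All its points $\tau'$ satisfy $D_{\tau'}=D_\tau$, so it is a single point and $\dim T=1$.

Thus $x\mapsto T_x$ is a nonconstant rational map to a symmetric power of $T$. It takes finitely many values on a general $D_\tau$, and hence is constant there. This provides $h$.

*Step 4: conclusion.* The restriction of $h$ to $S$ is constant on infinitely many fibres of $\varphi$, so it factors through $\varphi$. If $\operatorname{ord}_D$ is nonzero on $W$, Step 1 shows that $D_S$ misses a whole fibre. Then $D_S$ lies in a fibre, so $h$ is constant on $D_S$. Since the hyperplanes are generic, $h$ is constant on $D$.

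All these $D$ are thus vertical for the pencil of $K'\bar k'$ containing $h$. This property determines the pencil, so it is Galois stable and descends to a pencil $E'$ of $K'$. Applying (F) to the generic fibre over $E'$, we find that $W\cap V(E')$ has finite index in $W$.

The same argument applied to $\Phi^{-1}$ and $E'$ gives a pencil $E''$ of $K$ such that $V(E)\cap V(E'')$ has finite index in $V(E)$. By (F), the pencils $E$ and $E''$ have infinitely many common vertical divisors, so they coincide. This proves commensurability and bijectivity. ∎

### 2.4. Reconstruction

The pencils of $K/k$ are the points of the combinatorial geometry of algebraic dependence. By Evans–Hrushovski [EH] and Gismatullin [Gi, §4], in transcendence degree at least $5$ every isomorphism of such geometries is induced by an isomorphism of perfect closures.

**Theorem 2.4.** *Every weak equivalence between function fields over locally finite fields, one of which has transcendence degree $d\ge5$, is geometric.*

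*Proof.* We start with an observation. Let $z'$ be a visible valuation of $K'$, with finitely generated residue field, which is trivial on $E'$. Then the corresponding valuation $z$ is trivial on $E$. Indeed, $V(E')$ has infinite image in the dual of $D_{z'}$, so $V(E)$ has infinite image in the dual of $D_z$.

Let $E_1',\dots,E_d'$ be algebraically independent pencils, with smooth projective models $C_i$. Each group $V(E_i')\cap\Phi V(E_i)$ is ramified at infinitely many points of $C_i$. For $i<d$, choose such a point $P_i$ and a class $f_i$ in this group ramified at $P_i$. We can arrange that $P_1\times\dots\times P_{d-1}\times C_d$ meets the open set over which the separable part of $K'/E_1'\cdots E_d'$ is étale.

Uniformizers at the $P_i$ then define a visible valuation $z'$ of rank $d-1$, trivial on $E'_d$, for which the values of the $f_i$ are independent modulo $\ell$. The corresponding $z$ is trivial on $E_d$ and takes rationally independent values on suitable elements of $E_1,\dots,E_{d-1}$. So $E_1,\dots,E_d$ are algebraically independent.

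By symmetry, $E\mapsto E'$ is an isomorphism of geometries. It is induced by an isomorphism $\iota$, which we use to identify $K^i$ with $K'^i$.

Now let $z'$ be divisorial. By the observation, $z$ is trivial on every pencil on which $z'$ is trivial. If $z$ and $z'$ were independent, approximation would give an element $t$ with $z(t)>0$ and transcendental $z'$-residue, which is impossible. So $z$ refines $z'$. Both are visible of rank $1$, so $z=z'$. Corollary 1.7 completes the proof. ∎

## 3. From residue fields to function fields

Let $K'/k'$ be a regular function field over a perfect field, with a normal projective model $X$ of dimension at least $2$. Fix a spreading out of $X$ to a flat projective scheme, with geometrically integral and geometrically normal fibres, over a finitely generated subring of $k'$ containing $1/\ell$.

If a valuation $u$ of $k'$ is nonnegative on this subring, the generic point of the special fibre defines a valuation of $K'$ with the same value group. We call it the *Gauss extension* of $u$. Its residue field is the function field of the special fibre.

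**Proposition 3.1.** *Let $K/k$ be a function field and $\Phi\colon V(K)\to V(K')$ a weak equivalence. Suppose that for every sufficiently large finitely generated subring $R\subseteq k'$ there is a valuation $u_R$, with $R\subseteq\mathcal O_{u_R}$ and locally finite residue field, whose Gauss extension $w'_R$ is visible. Suppose further that the corresponding valuation $w_R$ of $K$ satisfies:*

1. *$Kw_R$ is transcendental over $kw_R$;*
2. *the residual weak equivalence is geometric.*

*Then $\Phi$ is geometric.*

*Proof.* Choose an ultrafilter on the directed set of rings $R$ which contains the final segments. The words "almost all $R$" refer to it. Let $F_R$ be the algebraic closure of $k'u_R$, of characteristic $p_R$, and let $F_R(X)$ be the function field of the geometric special fibre.

The ultraproduct $\mathbb F$ of the $F_R$ is an algebraically closed extension of $k'$. Let $\Lambda$ be the ultraproduct of the fields $F_R(X)^i$. The subfield $\mathbb F(X)\subseteq\Lambda$ consists of the families of functions in $F_R(X)$ whose polar divisors have bounded degree, since such functions are quotients of forms of bounded degree. We call these families *bounded*.

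*Step 1: every element of $K^\times$ is a $w_R$-unit for almost all $R$.* Let $w_\infty$ be the limit of the $w_R$. If $g\in1+\mathfrak m_{w_\infty}$, then $\Phi g$ becomes an $\ell$-th power in $\mathbb F(X)$. So it is unramified at every divisorial valuation $z'$ of $K'/k'$. Thus $I_z\subseteq D_{w_\infty}$ for the corresponding $z$, and $z$ is comparable with $w_\infty$ by (1).

The valuation $z$ cannot be a coarsening of $w_\infty$, because $1+\mathfrak m_{z'}$ contains classes ramified at other divisors. Hence $D_z\subseteq D_{w_\infty}$ for all $z'$. By Lemma 1.6, $1+\mathfrak m_{w_\infty}$ has trivial image in $V(K)$. Since $K$ has a discrete valuation independent of $w_\infty$, approximation forces $w_\infty$ to be trivial.

The residual isomorphisms therefore define an embedding $\iota\colon K\to\Lambda$, $t\mapsto(t_R)$. Fix $t_0\in K$ with $\Phi t_0$ ramified on $X$. Twisting each residual isomorphism by a power of Frobenius, we may assume that $t_{0,R}$ lies in $F_R(X)$ and is not a $p_R$-th power. For some $a\in\mathbb F_\ell^\times$ we have
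$$\iota(g)\equiv\Phi(g)^a\pmod{\Lambda^{\times\ell}}\qquad(g\in K^\times).\tag{2}$$

*Step 2: $\iota(K)\subseteq\mathbb F(X)^i$.* Let $t\in K$ with $\iota(t)\notin\mathbb F$. Write $t_R=s_R^{q_R}$, where $q_R\in p_R^{\mathbb Z}$ and $s_R\in F_R(X)$ is not a $p_R$-th power.

Choose a monic $P\in\mathbb Z[T]$ of degree $5$ which is separable over the prime field of $K$. By (2), applied to $P(t)$, the prime divisors along which $P(s_R)$ has order prime to $\ell$ have total degree at most a constant $c$.

Restrict $s_R$ to a general linear curve section, which is smooth of bounded genus $\mathsf g$. We get a separable map to $\mathbb P^1$ whose degree $n_R$ is the polar degree of $s_R$. All but at most $c$ points above the five roots of $P$ are ramified. The Riemann–Hurwitz formula gives
$$2\mathsf g-2\ \ge\ -2n_R+\tfrac52n_R-c .$$
So $(s_R)$ is bounded. In particular $\iota(t_0)$ is bounded.

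Now apply this to $t+t_0$. If $q_R>1$ for almost all $R$, then $(t+t_0)_R$ is not a $p_R$-th power. So it is bounded, and hence so is $\iota(t)$. If $q_R<1$ for almost all $R$, then $s_R+t_{0,R}^{1/q_R}$ is bounded, and hence so is $1/q_R$. In every case $\iota(t)\in\mathbb F(X)^i$.

Roots of bounded families are bounded, so (2) holds in $\mathbb F(X)^i$.

*Step 3: $\iota(K)\subseteq K'^i$.* We must show that every $\gamma\in\operatorname{Aut}(\mathbb F/k')$ fixes $\iota(K)$. It suffices to treat a nonconstant $t\in\iota(K^i)\cap\mathbb F(X)$ with $dt\ne0$. By (2), the functions $P(t)$ and $P(\gamma t)$ have the same divisor modulo $\ell$, for every nonzero polynomial $P$ over the prime field.

For all but finitely many $\alpha$ algebraic over the prime field, the zero divisor of $t-\alpha$ is reduced and shares no component with the polar divisor of $\gamma t$. On each of its components, $\gamma t$ is then constant, equal to a conjugate of $\alpha$. So $(t,\gamma t)$ contracts infinitely many divisors, and maps $X_{\mathbb F}$ dominantly to an irreducible plane curve $C$.

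In characteristic $0$, the values $\alpha\in\mathbb Q$ show that $C$ is the diagonal.

In characteristic $p$, the curve $C$ is defined over a finite field. All but finitely many of its algebraic points $(\alpha,\beta)$ have conjugate coordinates. Those over $\mathbb F_{p^n}$ lie on one of the curves $\beta=\alpha^{p^j}$ or $\alpha=\beta^{p^j}$ with $0\le j\le n/2$. If $C$ were none of these curves, Bézout's theorem would give $|C(\mathbb F_{p^n})|=O(p^{n/2})$, contradicting the Weil bounds. As neither $t$ nor $\gamma t$ is a $p$-th power, we get $\gamma t=t$.

*Step 4: $\iota_*=a\Phi$.* Let $z'$ be divisorial, with corresponding valuation $z$. By (2), the character $z'\circ\iota$ modulo $\ell$ generates $I_z$. So $z$ is a nontrivial coarsening of the real-valued valuation $z'\circ\iota$, and equals it. Corollary 1.7 and (2) give the claim.

*Step 5: $\iota(K)^i=K'^i$.* Regard $K$ as a subfield of $K'^i$. Since $V(K)\to V(K')$ is onto, we have:

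$(*)$ Distinct discrete valuations of any field with perfect closure $K'^i$ induce distinct nontrivial valuations on $K$.

The field $K'^i$ is transcendental over $kk'$. Otherwise $k$ would contain a transcendence basis over $k'$. Its reduction would be a transcendence basis for almost all $R$, contrary to hypothesis 1.

Let $k''$ be the algebraic closure of $kk'$ in $K'^i$. Then $K'^i=k''(Y)^i$ for a geometrically integral variety $Y$ of positive dimension. Choose $k_2\subseteq k''$, finitely generated over $k$, such that $Y$ is defined over $k_2$ and $K\subseteq k_2(Y)^i$. Let $y\in k_2(Y)$ be nonconstant.

If some $c\in k''$ is transcendental over $k_2$, a divisor with $y=c$ gives a valuation trivial on $k_2(Y)$. If some $c\in k''$ is separable over $k_2$ with minimal polynomial $Q$ of degree $>1$, a divisorial valuation of $k_2(Y)$ with $Q(y)=0$ has two extensions to $k''(Y)$, one with $y=c$ and one with $y\ne c$. Both contradict $(*)$, so $k''=k_2^i$.

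Hence $K'^i=M^i$, where $M=K\cdot k_2(Y)$ is finitely generated over $K$. If $M/K$ were transcendental, some discrete valuation of $M$ would be trivial on $K$. If it were finite with nontrivial separable part, some divisorial valuation of $K/k$ would split in $M$. By $(*)$, the extension $M/K$ is purely inseparable. ∎

## 4. Valuations of maximal rank

### 4.1. The generic rank

**Example 4.1.**

1. Let $k$ be henselian for a nontrivial real-valued valuation $v$. Choose $R$ containing an element of negative value. Every nontrivial $u$ with $R\subseteq\mathcal O_u$ is independent of $v$. By F. K. Schmidt's theorem its henselization is separably closed, so its value group is divisible. Hence $\rho(k)=0$.

2. Let $k^\times/k^{\times\ell}$ be finite. For each nonzero inertial $\sigma$ choose $b_\sigma\in k^\times$ with $v_\sigma(b_\sigma)>0$. If $R$ contains all the $b_\sigma^{-1}$, then every $u$ with $R\subseteq\mathcal O_u$ has $I_u=0$. Hence $\rho(k)=0$.

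3. Let $\operatorname{char}k\neq\ell$. A valuation of residue characteristic $\ne\ell$ and rank at least $n$ has $\mathbb Z_\ell^n$ inside its inertia group in the absolute Galois group. Taking $1/\ell\in R$, we get $\rho(k)\le\operatorname{cd}_\ell k(\sqrt{-1})$.

### 4.2. Excluding transcendence defect

For a valuation $w$ of a function field $K/k$, Abhyankar's inequality reads
$$\dim_{\mathbb Q}(wK/wk)\otimes\mathbb Q+\operatorname{trdeg}(Kw/kw)\le\operatorname{trdeg}(K/k).$$
If equality holds, $w$ has *no transcendence defect*; then $wK/wk$ and $Kw/kw$ are finitely generated. We also use that $\operatorname{rk}w\le\operatorname{rk}(w|_k)+\operatorname{trdeg}(K/k)$, and that a finite rank is unchanged in finite extensions.

We need three facts on tame valued fields from F.-V. Kuhlmann's paper [Ku1]. Here $p$ denotes the characteristic exponent of the residue field.

**(T1)** Every valued field has an algebraic extension which is a tame field, with value group the $p$-divisible hull and residue field the perfect closure of the given ones (Pank's theorem; see [Ku1, §2]).

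**(T2)** Let $L$ be tame and $L_0$ algebraically closed in $L$, with algebraic residue extension. Then $L_0$ is tame, the residue fields coincide, and the quotient of the value groups is torsion-free [Ku1, Lem. 3.7].

**(T3)** A tame field is perfect, and is existentially closed, as a valued field, in each of its immediate extensions [Ku1, Thm. 1.4].

Their use for approximating valuations follows [Ku2].

Let $K'/k'$ be a function field of transcendence degree $d'\ge3$ with $\rho=\rho(k')<\infty$. Choose $y\in K'$ transcendental over $k'$, and let $k_1$ be the algebraic closure of $k'(y)$ in $K'^i$. We form Gauss extensions for the function field $K'k_1/k_1$, which has transcendence degree $d'-1\geq2$.

**Proposition 4.2.** *Let $K/k$ be a function field of transcendence degree $d\ge2$, and $\Phi\colon V(K)\to V(K')$ a weak equivalence. Suppose that $\Phi$ comes from an equivalence, or that $\operatorname{char}K>0$.*

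*For every sufficiently large finitely generated subring $R_1\subseteq k_1$ there is a valuation $u_1$, with $R_1\subseteq\mathcal O_{u_1}$ and locally finite residue field, whose Gauss extension $w'$ is visible and has the following property. The corresponding valuation $w$ of $K$ has residue characteristic $\neq\ell$, and $Kw$ is finitely generated over $kw$, of transcendence degree at least $d-\rho-1$.*

*Proof. Step 1: the choice of $w'$.* Choose a finitely generated ring $R\subseteq k'$ which contains $1/\ell$ and realizes the minimum defining $\rho$. Enlarge it so that $R_1$ is integral over $R[y,1/Q]$ for a monic $Q\in R[y]$.

Let $\mathfrak p$ be a maximal ideal of $R$, with residue field $\mathbb F_q$. Let $B$ be the finite set consisting of generators of $\mathfrak p$ and of the elements $b^q-b$, for $b$ in a finite set of generators of $R$. A valuation of $k'$ is centred at $\mathfrak p$ if and only if it is positive on $B$.

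Among these valuations choose $u$ of maximal rank $r\le\rho$. Refining $u$, we may assume that its residue field is locally finite.

Compose the Gauss extension of $u$ to $k'(y)$ with a finite place of $(k'u)(y)$ at which $Q$ does not vanish. Let $u_1$ be an extension of the result to $k_1$. Then $R_1\subseteq\mathcal O_{u_1}$, and the Gauss extension $w'$ is visible of rank $r+1$. Its residue field $\kappa'$ is a function field of transcendence degree $d'-1$ over a locally finite field. Put $\kappa=Kw$.

Let $O$ be the set of inertial $\sigma\in\mathcal G(K')$ such that $v_\sigma$ is positive on $B$. By compactness of the patch topology, $O$ is open in the set of inertial characters. It meets $I_{w'}$, since some $\sigma\in I_{w'}$ has $v_\sigma=w'$. By Lemma 1.3(3) and the maximality of $r$, we have:

$(**)$ A commutative group of inertial characters of $K'$ which meets $O$ has dimension at most $r+d'$.

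Refine $w'$ by a full flag at a smooth point of a model of $\kappa'$. The inertia group of the refinement has dimension $r+d'$ and meets $O$. Let $A\subseteq D_w$ be the matching group. By Lemma 1.5, applied to $\kappa'$, and Lemma 1.3(3), we have $A\subseteq I_{\tilde w}$ for a refinement $\tilde w$ of $w$.

*Step 2: $\operatorname{char}\kappa\ne\ell$.* This is clear if $\operatorname{char}K>0$. Suppose that $\Phi$ comes from an equivalence and that $\operatorname{char}\kappa=\ell$.

Choose $w'$-units $s,t$ such that $\bar s$ is nontrivial in $V(\kappa')$ and $1-\bar s,1-\bar t$ are part of a regular system of parameters at a smooth point of a model of $\kappa'$. Since $\operatorname{char}\kappa'\ne\ell$, so are $1-\bar s$ and $1-\bar s\bar t^{\,\ell}$. Hence $\sigma\wedge\tau$ is nonzero on this pair, for some commuting $\sigma,\tau\in\mathcal G(\kappa')$.

The classes of $s$, $1-s$ and $1-st^\ell$ correspond to classes of $w$-units $x,y_1,y_2\in K$. We have $\{x,y_1\}=\{x,y_2\}=0$, and by specialization the same relations hold in $K_2(\kappa)/\ell$. Hence $d\bar x\wedge d\bar y_j=0$ in $\Omega^2_\kappa$.

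As $\bar x$ is not an $\ell$-th power, $d\bar x\ne0$, and so $d\bar y_1\wedge d\bar y_2=0$. By the Bloch–Gabber–Kato theorem [BK, Thm. 2.1], the map $d\log\colon K_2(\kappa)/\ell\to\Omega^2_\kappa$ is injective. Thus $\{\bar y_1,\bar y_2\}=0$, which contradicts the existence of $\sigma,\tau$.

*Step 3: $w$ has no transcendence defect.* Suppose the contrary. Then there is an intermediate field $K_0$ of transcendence degree $d-1$ over $k$ such that $wK/wK_0$ is torsion and $\kappa/K_0w$ is algebraic.

Let $L/K$ be given by (T1), and let $L_0$ be the algebraic closure of $K_0$ in $L$. By (T2), $L_0$ is tame and $L/L_0$ is immediate. By Step 2, each $\sigma\in A$ extends uniquely to a character of
$$L^\times/(1+\mathfrak m_L)=L_0^\times/(1+\mathfrak m_{L_0}).$$
The extension lies in the inertia group of the extension of $\tilde w$.

Let $f_1,\dots,f_n\in K^\times$, and choose $c_j\in L_0$ with $f_j/c_j\in1+\mathfrak m_L$. The field $KL_0$ is the function field of a smooth affine curve over $L_0$ on which the $f_j$ are units. Its generic point is an $L$-point satisfying $w(f_j/c_j-1)>0$ for all $j$. By (T3), some $L_0$-point $z$ satisfies the same inequalities.

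Fix a uniformizer at $z$, and for $\sigma\in A$ define
$$\tilde\sigma(f)=\sigma(\operatorname{lc}_zf)\qquad(f\in K^\times).$$
Then $\tilde\sigma(f_j)=\sigma(f_j)$ for all $j$.

The point $z$ induces a divisorial valuation of $K/k$. Let $\zeta$ generate its inertia group; it kills every $f_j$. The characters $\zeta$ and $\tilde\sigma$ all lie in the inertia group of the composite of $z$ with $\tilde w|_{L_0}$. By Lemma 1.5, they generate a group $A_1$ which matches a commutative group of inertial characters of $K'$.

Choose the $f_j$ so that they separate the elements of $A$. Then $\dim A_1=r+d'+1$. Since $O$ is open among the inertial characters, we may add further $f_j$ so that the group matching $A_1$ still meets $O$. This contradicts $(**)$.

*Step 4.* By Step 3, both $\kappa/kw$ and $wK/wk$ are finitely generated. So the rational rank of $wK/wk$ is at most $\operatorname{rk}w=r+1$, and $\operatorname{trdeg}(\kappa/kw)\ge d-\rho-1$. ∎

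## 5. Proofs of the main theorems

Proposition 4.2 says nothing about the field $kw$, which a priori need not be finitely generated over a locally finite field. We settle this by running the argument a second time, with the two sides exchanged.

**Proposition 5.1.** *Let $K$ be a function field of transcendence degree at least $2$ over a locally finite field, and let $K'$ be a function field of transcendence degree at least $6$ over an arbitrary field $k'$. Then every weak equivalence between $K$ and $K'$ is geometric.*

*Proof.* Let $u$ be a valuation of $k'$. Take its Gauss extension with respect to a transcendence basis of $K'$, compose with the order of vanishing of one basis element, and extend to $K'$. The result is visible, of rank at least $\operatorname{rk}u$. Visible valuations of $K$ have bounded rank, so $\rho(k')<\infty$.

Apply Proposition 4.2. Both $Kw$ and $K'w'$ are function fields over locally finite fields, and the latter has transcendence degree at least $5$. By Theorem 2.4, the residual weak equivalence is geometric. Proposition 3.1, applied over $k_1$, finishes the proof. ∎

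*Proof of Theorem 1.* Apply Proposition 4.2. The residue field $Kw$ is a function field over $kw$, of transcendence degree at least
$$\operatorname{trdeg}(K/k)-\rho(k')-1\ge6 .$$
The residue field $K'w'$ is a function field of transcendence degree at least $2$ over a locally finite field. By Proposition 5.1, the residual weak equivalence is geometric. Both hypotheses of Proposition 3.1 therefore hold over $k_1$, and $\Phi$ is geometric. ∎

*Proof of Theorem 2.* By Harrison's criterion, Witt equivalent fields admit an equivalence with $\ell=2$. Theorem 1 and Example 4.1 then give $K^i\cong K'^i$. Conversely, in characteristic $\ne2$ the inclusion $K\subseteq K^i$ induces an equivalence, and hence an isomorphism of Witt rings. ∎

*Proof of Theorem 3.* Kummer theory identifies the first cohomology group with $K^\times/K^{\times\ell}$. Under this identification, the cup product of $x$ and $y$ vanishes exactly when $\{x,y\}=0$ in $K_2(K)/\ell$. Since $-1$ is an $\ell$-th power, an isomorphism of graded cohomology rings gives an equivalence, and Theorem 1 applies. ∎
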